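\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.5in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\newcommand{\KH}{\mathit{KH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Cat}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\uloc}{\mathcal{U}_{\mathrm{loc}}}
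\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tqed}{\leavevmode\unskip\nobreak\hfill$\triangleleft$}

\title{On the $K$-theory of Weyl algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homotopy $K$-theory of any ring $R$ is the ordinary algebraic $K$-theory of the Weyl algebra in infinitely many variables over $R$. This comes from a theorem about stable categories: tensoring with a spherical lift of that Weyl algebra is the $\A^1$-localization of finitary localizing invariants. We also obtain a plus construction for homotopy $K$-theory, a criterion for $K$-regularity, and the $K$-theory of Weyl algebras in finitely many variables over singular varieties of characteristic zero.
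\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about a ring which makes algebraic $K$-theory homotopy invariant. Let $A_1=\Z\langle x,y\rangle/(yx-xy-1)$. For a discrete ring $R$, let $A_n(R)=R\otimes_\Z A_1^{\otimes n}$ be the $n$th Weyl algebra over $R$, and let $A_\infty(R)$ be the union of the $A_n(R)$. We identify the $K$-theory of $A_\infty(R)$ with Weibel's homotopy $K$-theory \cite{Wei89} of $R$.

\begin{thm}\label{thm:rings}
For every discrete ring $R$, the ring $A_\infty(R)$ is $K$-regular and both maps
\[ K(A_\infty(R))\longrightarrow \KH(A_\infty(R))\longleftarrow \KH(R) \]
are equivalences. In particular, $K_i(A_\infty(R))\cong \KH_i(R)$ for all $i\in\Z$.
\end{thm}

Theorem~\ref{thm:rings} addresses two problems. The first is to remove the hypothesis from Quillen's computation $K(A_n(R))\simeq K(R)$, which requires $R$ to be regular Noetherian \cite[\S6, Theorem 7]{Qui}. The second is to find an algebraic counterpart of Karoubi's conjecture. Tensoring a $C^*$-algebra with the compact operators makes its algebraic $K$-theory homotopy invariant and turns it into topological $K$-theory \cite{Hig,SW}. Is there a single ring which, by an ordinary tensor product, turns $K$ into $\KH$ for all rings?\footnote{We have not found this question posed in print in this form.} The theorem says that $A_\infty(\Z)$ is such a ring. The mechanism can already be seen in $K_1$.

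\begin{exm}\label{exm:intro}
Let $R=k[\epsilon]/\epsilon^2$ for a field $k$. The unit $1-\epsilon$ is nonzero in $K_1(R)$, and the homotopy $1-t\epsilon$ kills it in $\KH_1(R)$. In $A_1(R)$ it factors as
\[ 1-\epsilon=(1-\epsilon yx)(1-\epsilon xy)^{-1}. \]
Units of the form $1-ab$ and $1-ba$ always have the same class in $K_1$. So $1-\epsilon$ dies in $K_1(A_1(R))$, and no homotopy is needed.
\tqed
\end{exm}

Our main result is a version of Theorem~\ref{thm:rings} for stable categories and arbitrary finitary localizing invariants. It uses a connective $\E_1$-algebra $\W$ with $\Z\otimes\W\simeq A_1$, its tensor powers $\W_n$, and their colimit $\W_\infty$ (Construction~\ref{cnstr:weyl}).

\begin{thm}\label{thm:main}
Let $E$ be a finitary localizing invariant.
\begin{enumerate}
\item The invariant $E(-\otimes\W_\infty)$ is $\A^1$-invariant.
\item If $E$ is $\A^1$-invariant, then $E(\cC)\to E(\cC\otimes\W_n)$ is an equivalence for every $\cC$ and every $n\le\infty$.
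\end{enumerate}
Consequently $E\to E(-\otimes\W_\infty)$ is the initial map from $E$ to an $\A^1$-invariant finitary localizing invariant.
\end{thm}

The proof is in Section~\ref{sec:main}. For (2) we use the grading on $\W$: its graded modules are built from modules over $\Ss$ and over a polynomial ring. For (1) we start from the fact that the failure of $\A^1$-invariance is measured by nilpotent endomorphisms. Each class is carried by a natural endomorphism of some finite order $N$, and it dies as soon as $1-z$ is trivial in $K_1$ of a truncated polynomial ring $T[z]/z^N$. Repeating Example~\ref{exm:intro} shows that this happens for $T=A_r(\Z)$ once $2^r\ge N$. This half of the argument uses a single property of the Weyl algebra, which we can summarize as follows:
\begin{quote}
\emph{$K$-theory is homotopy invariant once $1$ is a commutator in infinitely many independent ways.}
\end{quote}

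The earlier results closest to Theorem~\ref{thm:main}(1) are analytic. Stable $C^*$-algebras are $K$-regular \cite{Hig,Ros}, and Corti\~nas and Thom proved homotopy invariance theorems for locally convex algebras stabilized by operator ideals \cite{CT08}. Part (2) is the algebraic counterpart of Cuntz's theorem that the complex Weyl algebra is equivalent to $\mathbb{C}$ in bivariant $K$-theory of locally convex algebras \cite{Cun}; see also \cite{GV}. On the categorical side, Efimov proved that the $\A^1$-localization of localizing motives is smashing \cite{Efi}, and Ramzi, Sosnilo and Winges proved that every motive comes from some stable category \cite{RSW}. Together these show that $\KH$ is obtained from $K$ by tensoring with some stable category, but they produce neither a connective nor a discrete ring. In Section~\ref{sec:complements} we deduce Theorem~\ref{thm:rings} and show that Efimov's idempotent algebra is the motive of $\W_\infty$.

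In Section~\ref{sec:finite} we turn to finitely many variables. Over a singular variety of characteristic zero, each pair of variables moves the difference between $K$ and $\KH$ up by two degrees.

\begin{thm}\label{thm:finite}
Let $R$ be a finitely generated commutative algebra of dimension $d$ over a field of characteristic zero. There is an equivalence
\[ \fib\big(K(A_n(R))\to \KH(R)\big)\simeq\Sigma^{2n}\fib\big(K(R)\to \KH(R)\big). \]
In particular:
\begin{enumerate}
\item $K_i(A_n(R))\cong \KH_i(R)$ for $i\le 2n-d$.
\item For $n\geq 1$, the map $K(R)\to K(A_n(R))$ is an equivalence if and only if $R$ is regular.
\end{enumerate}
\end{thm}

So for these rings the hypothesis in Quillen's computation is necessary as well as sufficient. Our proof of Theorem~\ref{thm:finite} uses cdh descent, and so it leaves the following open.

\begin{qst}
Does the displayed equivalence in Theorem~\ref{thm:finite} hold for every associative $\Q$-algebra?
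\end{qst}

Section~\ref{sec:examples} contains a criterion for $K$-regularity, a Thom isomorphism for locally nilpotent derivations, and examples which show that the hypotheses of our theorems are needed.

\subsection*{Notations and Conventions}

\begin{itemize}
\item Categories are $\infty$-categories and rings are $\E_1$-algebras in spectra. Ordinary unital rings are called discrete. Modules are right modules unless stated otherwise, and $\map$ denotes a mapping spectrum.
\item $\Cat$ is the category of small idempotent complete stable categories. For a ring $A$ we abbreviate $\cC\otimes\Perf(A)$ to $\cC\otimes A$.
\item $\Ss[t]=\Sigma^\infty_+\mathbb{N}$. It is an $\E_\infty$-algebra, and it is the free ring on a class of degree $0$. We write $\cC[t]$ for $\cC\otimes\Ss[t]$.
\item A localizing invariant is a functor $E\colon\Cat\to\mathrm{Sp}$ which takes localization sequences to cofiber sequences \cite{BGT}. We write $E(A)$ for $E(\Perf(A))$. We call $E$ \emph{finitary} if it preserves filtered colimits, and \emph{$\A^1$-invariant} if $E(\cC)\to E(\cC[t])$ is always an equivalence. All of these properties pass from $E$ to $E(\cC\otimes-)$.
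\item By additivity, the homotopy class of $E(f)$ depends only on the class of the exact functor $f\colon\cC\to\cD$ in $K_0(\Fun^{\ex}(\cC,\cD))$.
\item $K$ is non-connective $K$-theory. A discrete ring $R$ is \emph{$K$-regular} if $K(R)\simeq K(R[t_1,\dots,t_p])$ for all $p$.
\item A $\Z$-grading on a ring or module is called its \emph{weight}, and $M^{(j)}$ is the part of weight $j$.
\end{itemize}

\section{The Main Theorem}\label{sec:main}

This section contains the proof of Theorem~\ref{thm:main}. After constructing $\W$ we prove part (2), and then part (1). The two arguments are independent.

\begin{cnstr}\label{cnstr:weyl}
Let $\Ss\{x,y\}$ be the free graded ring on classes $x$ and $y$ of degree $0$ and of weights $1$ and $-1$. Let $\Ss\{r\}$ be free on a class of degree and weight $0$. We define $\W$ to be the pushout in graded rings of
\[ \Ss\xleftarrow{\ r\mapsto 0\ }\Ss\{r\}\xrightarrow{\ r\mapsto yx-xy-1\ }\Ss\{x,y\}. \]
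Forgetting the grading, we put $\W_n=\W^{\otimes n}$, and we let $\W_\infty$ be the colimit of the $\W_n$ along the unit maps.
\tqed
\end{cnstr}

\begin{lem}\label{lem:weyl}
The ring $\W$ is connective, and $\Z\otimes\W\simeq A_1$ as graded rings. Moreover:
\begin{enumerate}
\item The ring map $\Ss[\theta]\to\W^{(0)}$ sending $\theta$ to $xy$ is an equivalence.
\item The cofiber of left multiplication $x\colon\W^{(j-1)}\to\W^{(j)}$ vanishes for $j>0$. For $j=0$ the class of $1$ identifies it with $\Ss$.
\end{enumerate}
\end{lem}

\begin{proof}
A pushout of connective rings is connective. The ring $\Z\otimes\W$ is modeled by the dg algebra $\Z\langle x,y,\rho\rangle$ with $|\rho|=1$ and $d\rho=yx-xy-1$. Filter it by word length, counting $\rho$ twice. The associated graded has $d\rho=yx-xy$, and it is the Koszul resolution of $\Z[x,y]$. So the homology is concentrated in degree zero, where it is $A_1$.

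A map of connective spectra is an equivalence if it is one on integral homology. We may therefore check (1) and (2) in $A_1$, which has the basis $x^ay^b$. Statement (1) follows from $x^ay^a=\theta(\theta-1)\cdots(\theta-a+1)$. For (2), left multiplication by $x$ is injective and its cokernel has the basis $y^b$, with $y^b$ in weight $-b$.
\end{proof}

For a graded ring $A$, let $P_n$ be the free graded module on a generator of weight $n$, so that $\map(P_n,M)=M^{(n)}$. Let $\Perf^{\gr}(A)$ be the thick subcategory generated by the $P_n$, and let $\sigma$ be the shift of weights with $\sigma P_n=P_{n+1}$. The next lemma is a form of the Pimsner--Voiculescu sequence. Over a discrete base it is due to Tabuada \cite{Tab}; see also \cite{CT07}. We include a proof because we need it over the sphere.

\begin{lem}\label{lem:orbit}
For a graded ring $A$ and an $\A^1$-invariant localizing invariant $E$ there is a cofiber sequence
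\[ E(\Perf^{\gr}(A))\xrightarrow{1-\sigma}E(\Perf^{\gr}(A))\longrightarrow E(A), \]
in which the second map is induced by forgetting the grading.
\end{lem}

\begin{proof}
Give $\tau$ weight $1$, and put $\cB=\Perf^{\gr}(A)$ and $\cA=\Perf^{\gr}(A[\tau])$. Setting $\tau=1$ identifies $\Perf^{\gr}(A[\tau^{\pm1}])$ with $\Perf(A)$. Inverting $\tau$ therefore gives a localization sequence
\[ \cT\longrightarrow\cA\longrightarrow\Perf(A), \]
where $\cT$ is generated by the modules $P_n$ with $\tau$ acting by zero. Consider four functors:
\begin{itemize}
\item $j\colon\cB\to\cA$ is base change along $A\to A[\tau]$;
\item $j'\colon\cA\to\cB$ is base change along $\tau\mapsto0$;
\item $i\colon\cB\to\cT$ is restriction along $\tau\mapsto 0$;
\item $i'\colon\cT\to\cB$ is restriction along $A\to A[\tau]$.
\end{itemize}
The last is well defined because it sends the generators of $\cT$ to the $P_n$. We have $j'j\simeq\mathrm{id}$ and $i'i\simeq\mathrm{id}$.

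Let $t$ have weight $0$. Since $E$ is $\A^1$-invariant, the evaluations $\cD[t]\to\cD$ at $t=0$ and $t=1$ induce the same map on $E$, for any $\cD$. Base change along $\tau\mapsto\tau t$ is a functor $\cA\to\cA[t]$ which evaluates to $jj'$ at $t=0$ and to the identity at $t=1$. So $E(j)$ is an equivalence.

For $M\in\cT$, regard $M[t]$ as a graded $A[\tau,t]$-module by restricting along $(\tau,t)\mapsto(\tau t,t)$. This construction is exact and sends $iP_n$ to $(iP_n)[t]$, so it defines a functor $\cT\to\cT[t]$. It evaluates to $ii'$ at $t=0$ and to the identity at $t=1$. So $E(i)$ is an equivalence too.

Finally, the composite of $i$ with the inclusion $\cT\to\cA$ is the cofiber of $\tau\colon j\sigma\to j$. It therefore induces $E(j)\circ(1-\sigma)$. The composite of $j$ with $\cA\to\Perf(A)$ forgets the grading.
\end{proof}

\begin{prop}\label{prop:trivial}
If $E$ is an $\A^1$-invariant finitary localizing invariant, then $E(\Ss)\to E(\W)$ is an equivalence.
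\end{prop}

\begin{proof}
Let $\cB=\Perf^{\gr}(\W)$, and let $\cB_{[a,b]}$ be the thick subcategory generated by $P_a,\dots,P_b$. Each $P_n$ determines a functor $\Perf(\Ss)\to\cB$. We claim that the resulting map
\[ \bigoplus_{a\le n\le b}E(\Ss)\longrightarrow E(\cB_{[a,b]}) \]
is an equivalence. For $a=b$, Lemma~\ref{lem:weyl}(1) gives $\cB_{[b,b]}\simeq\Perf(\Ss[\theta])$, and the claim is $\A^1$-invariance.

For $a<b$, let $Q$ be the cofiber of $x\colon P_{a+1}\to P_a$. By Lemma~\ref{lem:weyl}(2), $\map(P_m,Q)=0$ for $m>a$, and $\map(P_a,Q)\simeq\Ss$. So $Q$ is right orthogonal to $\cB_{[a+1,b]}$, and it becomes equivalent to $P_a$ in the quotient by this subcategory. The endomorphism ring of $P_a$ in the quotient is therefore $\map(P_a,Q)\simeq\Ss$. We obtain a localization sequence
\[ \cB_{[a+1,b]}\longrightarrow\cB_{[a,b]}\longrightarrow\Perf(\Ss) \]
which is split by $P_a$. The claim follows by induction.

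As $E$ is finitary, $E(\cB)\simeq\bigoplus_{n\in\Z}E(\Ss)$, and $\sigma$ shifts the summands. On homotopy groups $1-\sigma$ is injective, and the summand of $P_0$ maps isomorphically to its cokernel. Now apply Lemma~\ref{lem:orbit}.
\end{proof}

Over a field of characteristic zero, the structure of graded $A_1$-modules used here was described by Smith \cite{Smi}.

We turn to part (1). Let $\Nil$ be the thick subcategory of $\Perf(\Ss[s])$ generated by $\Ss=\cof(s)$. Thus $\Nil\simeq\Perf(\Lambda)$ for $\Lambda=\End_{\Ss[s]}(\Ss)$. The functor $\Perf(\Ss)\to\Nil$ which lets $s$ act by zero is split by forgetting $s$. For a ring $T$ we write
\[ \widetilde E(\Nil\otimes T)=\cof\big(E(T)\to E(\Nil\otimes T)\big). \]
The following lemma goes back to the fundamental theorem of Bass and Quillen. Burklund and Levy use it in this form, to test $\A^1$-invariance on the ring $\Lambda$, in \cite[Example 4.9 and Proposition 5.1]{BL}.

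\begin{lem}\label{lem:fundamental}
For every localizing invariant $E$ there is a cofiber sequence
\[ \widetilde E(\Nil)\longrightarrow E(\Ss)\longrightarrow E(\Ss[t]). \]
\end{lem}

\begin{proof}
Let $\mathbb P^1$ be the projective line glued from $\Ss[t]$ and $\Ss[s]$ along $s=t^{-1}$. There is a localization sequence $\Nil\to\Perf(\mathbb P^1)\to\Perf(\Ss[t])$. By Beilinson's decomposition \cite[\S7.2.2]{SAG}, $E(\Perf(\mathbb P^1))$ is the sum of two copies of $E(\Ss)$, given by $\mathcal O$ and by $\cof(\mathcal O(-1)\to\mathcal O)$. The second object is the image of $\Ss\in\Nil$. Dividing the first two terms by this copy of $E(\Ss)$ gives the sequence.
\end{proof}

The computation which makes the nil term vanish takes place in $K_1$ of a discrete ring.

\begin{lem}\label{lem:k1}
Let $T_1,\dots,T_r$ be discrete rings, in each of which $1$ is a sum of additive commutators. Let $T=T_1\otimes_\Z\dots\otimes_\Z T_r$. If $N\le2^r$, then $1-z$ is trivial in $K_1(T[z]/z^N)$.
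\end{lem}

\begin{proof}
In any ring, if $ab$ is nilpotent then $1-ab$ and $1-ba$ have the same class in $K_1$. Indeed, elementary operations reduce $\left(\begin{smallmatrix}1&a\\b&1\end{smallmatrix}\right)$ both to $\mathrm{diag}(1-ab,1)$ and to $\mathrm{diag}(1,1-ba)$.

We show by induction on $m\le r$ that the class of $1-z$ is represented by some $1-c$, where $c$ is divisible by $z^{2^m}$ and has coefficients in the image of $T_1\otimes\dots\otimes T_m$. For $m=0$ take $c=z$. Given $c$ for some $m<r$, write $1=\sum_k(a_kb_k-b_ka_k)$ in $T_{m+1}$. The $a_k$ and $b_k$ commute with $c$, so the unit
\[ v=\prod_k(1-ca_kb_k)(1-cb_ka_k)^{-1} \]
is trivial in $K_1$. It is congruent to $1-c$ modulo $z^{2^{m+1}}$. Hence $(1-c)v^{-1}$ is a representative of the required form for $m+1$. When $m=r$ we have $c=0$.
\end{proof}

The next proposition carries this computation over to an arbitrary invariant. It is a noncommutative variant of the continuous action of big Witt vectors on Nil groups, due to Bloch, Stienstra and Weibel; see \cite{Sti,Wei81}.

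\begin{prop}\label{prop:kill}
Let $T_1,T_2,\dots$ be connective rings such that $1$ is a sum of commutators in each $\pi_0T_m$. Let $E$ be a finitary localizing invariant. Then every class $\alpha\in\pi_*E(\Nil)$ maps to zero in $\pi_*\widetilde E(\Nil\otimes T_1\otimes\dots\otimes T_r)$ for some $r$.
\end{prop}

\begin{proof}
We first find a bound on nilpotence. The ring $\Lambda$ is a filtered colimit of compact rings and $E$ is finitary. So $\alpha$ comes from $E(A)$ for a map $A\to\Lambda$ with $A$ compact. The functor
\[ \iota\colon\Perf(A)\to\Perf(\Lambda)\simeq\Nil \]
is given by tensoring with an $(A,\Ss[s])$-bimodule $M$ whose underlying $\Ss[s]$-module is $\Ss$. We view $M$ as a left $A$-module with an endomorphism $\nu$, the action of $s$.

The fiber of $A\otimes A\to A$ is the $\E_1$-cotangent complex of $A$ \cite[Theorem 7.3.5.1]{HA}. It is a compact bimodule because $A$ is a compact ring. Hence $A$ is a compact bimodule, and $M\simeq A\otimes_AM$ lies in the thick subcategory of left modules generated by $A\otimes M\simeq A$. So $M$ is a compact left $A$-module. The map $\nu$ is null on underlying spectra, so $M[\nu^{-1}]=0$. By compactness, $\nu^N=0$ in $\pi_0\End_A(M)$ for some $N$.

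Choose $r$ with $2^r\ge N$. Put $T=T_1\otimes\dots\otimes T_r$ and $C=\tau_{\ge0}\End_A(M)$. The ring $C\otimes T[s]$ acts by endomorphisms on the $(A,T[s])$-bimodule $M\otimes T[s]$, which is perfect over $T[s]$. This gives an exact functor
\[ \Phi\colon\Perf(C\otimes T[s])\longrightarrow\Fun^{\ex}\big(\Perf(A),\Perf(T[s])\big) \]
sending the free module to $-\otimes_A(M\otimes T[s])$. Consider the localization sequence
\[ \cK\longrightarrow\Perf(C\otimes T[s])\longrightarrow\Perf(C\otimes T[s^{\pm1}]), \]
where $\cK$ is generated by $\cof(s)$. The element $s-\nu=s(1-\nu s^{-1})$ becomes a unit after inverting $s$, so $\cof(s-\nu)$ also lies in $\cK$. We compute $\Phi$ on these two objects.
\begin{itemize}
\item $\Phi(\cof(s))$ is given by $M\otimes T$ with $s$ acting by zero. It factors through $\Perf(T)\to\Nil\otimes T$. In particular $\Phi$ carries $\cK$ into $\Fun^{\ex}(\Perf(A),\Nil\otimes T)$.
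\item $\Phi(\cof(s-\nu))$ is given by $M\otimes T$ with $s$ acting by $\nu$, by the standard two-term resolution of a module over $\Ss[s]$. So it is the composite of $\iota$ with $\Nil\to\Nil\otimes T$.
\end{itemize}
By additivity it now suffices to prove that $[\cof(s-\nu)]=[\cof(s)]$ in $K_0(\cK)$.

Up to sign, the difference of these classes is the image of the unit $1-\nu s^{-1}$ under the boundary map
\[ K_1(C\otimes T[s^{\pm1}])\longrightarrow K_0(\cK). \]
The ring $C\otimes T[s^{\pm1}]$ is connective, so its $K_1$ is that of its $\pi_0$ \cite[Lemma 2.4]{LT}. There $1-\nu s^{-1}$ is the image of $1-z$ under the ring map
\[ (\pi_0T)[z]/z^N\longrightarrow\pi_0C\otimes_\Z\pi_0T[s^{\pm1}],\qquad z\longmapsto\nu s^{-1}. \]
Its class vanishes by Lemma~\ref{lem:k1}.
\end{proof}

\begin{cor}\label{cor:infinite}
Let $T_1,T_2,\dots$ be as in Proposition~\ref{prop:kill}, and let $T_\infty$ be the colimit of the rings $T_1\otimes\dots\otimes T_m$. Then $E(-\otimes T_\infty)$ is $\A^1$-invariant for every finitary localizing invariant $E$.
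\end{cor}

\begin{proof}
Replacing $E$ by $E(\cC\otimes-)$, it suffices to show that $E(T_\infty)\to E(T_\infty[t])$ is an equivalence. By Lemma~\ref{lem:fundamental} its fiber is $\widetilde E(\Nil\otimes T_\infty)$. Since $E$ is finitary, any homotopy class in this spectrum comes from $E(\Nil\otimes T_1\otimes\dots\otimes T_m)$ for some $m$. It dies at a later stage, by Proposition~\ref{prop:kill} applied to the invariant $E(-\otimes T_1\otimes\dots\otimes T_m)$ and the rings $T_{m+1},T_{m+2},\dots$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Corollary~\ref{cor:infinite} with every $T_m=\W$. For finite $n$, part (2) follows by applying Proposition~\ref{prop:trivial} to the invariants $E(\cC\otimes\W_m\otimes-)$. The case $n=\infty$ follows because $E$ is finitary.

Write $LE=E(-\otimes\W_\infty)$, with unit $\eta_E\colon E\to LE$. By (1) and (2), $\eta_{LE}$ is an equivalence. The map $L\eta_E$ differs from $\eta_{LE}$ by the exchange of the two factors of $\W_\infty\otimes\W_\infty$, so it is an equivalence as well. Hence $L$ is a localization \cite[Proposition 5.2.7.4]{HTT}. By (1) and (2) again, its local objects are exactly the $\A^1$-invariant ones.
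\end{proof}

\section{Complements}\label{sec:complements}

We now translate Theorem~\ref{thm:main} into two other settings: discrete rings and schemes, and localizing motives.

\subsection{Homotopy $K$-theory}\

For a $\Z$-linear category $\cC$, homotopy $K$-theory is the geometric realization
\[ \KH(\cC)=|K(\cC\otimes_\Z\Z[\Delta^\bullet])|, \]
where $\Z[\Delta^p]=\Z[t_0,\dots,t_p]/(\sum t_i-1)$.

\begin{prop}\label{prop:kh}
For every $\Z$-linear $\cC\in\Cat$ and every $n\le\infty$, the map $\KH(\cC)\to \KH(\cC\otimes\W_n)$ is an equivalence. So is the map $K(\cC\otimes\W_\infty)\to \KH(\cC\otimes\W_\infty)$.
\end{prop}

\begin{proof}
The functor $\KH(\cC\otimes-)$ is a colimit of finitary localizing invariants, so it is one too. It is $\A^1$-invariant by Weibel's simplicial homotopy \cite{Wei89}. The first claim is therefore Theorem~\ref{thm:main}(2). Each $\Z[\Delta^p]$ is a polynomial ring, so by Theorem~\ref{thm:main}(1) the simplicial spectrum which defines $\KH(\cC\otimes\W_\infty)$ is constant.
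\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rings}]
Since $A_1$ is a free abelian group, Lemma~\ref{lem:weyl} gives $R\otimes\W_n\simeq A_n(R)$ for all $n\le\infty$. Now apply Theorem~\ref{thm:main}(1) and Proposition~\ref{prop:kh} to $\Perf(R)$.
\end{proof}

Every classical description of algebraic $K$-groups now applies to $\KH$, with no regularity assumption.

\begin{cor}
For every discrete ring $R$,
\[ \Omega^\infty \KH(R)\simeq K_0(A_\infty(R))\times B\mathrm{GL}(A_\infty(R))^+. \]
In particular, $\KH_0(R)$ is the Grothendieck group of finitely generated projective $A_\infty(R)$-modules, and $\KH_1(R)$ is the abelianization of $\mathrm{GL}(A_\infty(R))$.
\end{cor}

\begin{rmk}
In the other direction, the $K$-theory of infinite Weyl algebras inherits the properties of $\KH$ established in \cite{Wei89}. The functor $R\mapsto K(A_\infty(R))$ is invariant under nilpotent ideals and takes Milnor squares to pullbacks.
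\tqed
\end{rmk}

\subsection{The motive of the Weyl algebra}\

Let $\uloc\colon\Cat\to\Mot$ be the universal finitary localizing invariant \cite{BGT}. We use three results of Efimov \cite[Theorems 0.1, 8.1 and 9.3]{Efi}.
\begin{itemize}
\item The category $\Mot$ is rigid, and in particular dualizable.
\item The quotient of $\Mot$ by the localizing ideal generated by the reduced motive $\mathbf N$ of $\Ss[t]$ is given by tensoring with an idempotent algebra $\mathbf A$.
\item For a connective ring $R$, $\map(\mathbf A,\uloc(R))\simeq\fib(K(R)\to\TC(R))$.
\end{itemize}

\begin{cor}
There is an equivalence $\mathbf A\simeq\uloc(\W_\infty)$ under the unit. Hence, for connective $R$, the fiber of the cyclotomic trace is $\map(\uloc(\W_\infty),\uloc(R))$.
\end{cor}

\begin{proof}
As $\Mot$ is dualizable, the colimit preserving functors $G\colon\Mot\to\mathrm{Sp}$ jointly detect equivalences. Applying Theorem~\ref{thm:main}(1) to each $G\circ\uloc$ shows that $\mathbf N\otimes\uloc(\W_\infty)=0$. The fiber of the unit of $\mathbf A$ lies in the ideal generated by $\mathbf N$, so $\uloc(\W_\infty)\simeq\mathbf A\otimes\uloc(\W_\infty)$. Applying Theorem~\ref{thm:main}(2) to each $G(\mathbf A\otimes\uloc(-))$ shows that $\mathbf A\simeq\mathbf A\otimes\uloc(\W_\infty)$.
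\end{proof}

\section{$K$-theory in finitely many variables}\label{sec:finite}

Here we prove Theorem~\ref{thm:finite}. The method is the one by which Corti\~nas, Haesemeyer and Weibel describe the fiber of $K\to \KH$ through cyclic homology \cite{CHW}. Proposition~\ref{prop:kh} lets us run it with coefficients in a Weyl algebra.

\subsection{Recollections on cdh descent}\

Fix a field $k$ of characteristic zero. We work with presheaves of spectra on separated $k$-schemes of finite type, and write $L$ for cdh sheafification. Hochschild and cyclic homology are taken over $\Q$. We need the following facts.
\begin{enumerate}
\item[(a)] A map of presheaves which is an equivalence on smooth affine schemes becomes an equivalence after applying $L$. This follows from resolution of singularities and the hypercompleteness of the cdh topology \cite{Voe}.
\item[(b)] $\KH$ is a cdh sheaf \cite{Hae}.
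\item[(c)] The fiber $K^{\mathrm{inv}}$ of $K\to\TC$ is truncating, meaning that its value on a connective ring depends only on $\pi_0$ \cite{DGM}. Truncating localizing invariants are cdh sheaves \cite[Theorem A.2]{LT}. On $\Q$-linear categories, $\TC$ is negative cyclic homology $\HC^-$.
\item[(d)] $\HH(A_n(\Q))\simeq\Sigma^{2n}\Q$; see \cite{Sri}.
\item[(e)] A scheme of dimension $d$ is $K_i$-regular for all $i\le -d$ \cite{CHSW}.
\item[(f)] If $R$ is a finitely generated commutative $k$-algebra and $K(R)\to \KH(R)$ is an equivalence, then $R$ is regular \cite[Theorem 0.1]{CHW}.
\end{enumerate}

\subsection{The shift by two}\

For a scheme $X$ write $X_n=\Perf(X)\otimes\W_n$, and let $F_n(X)$ be the fiber of
\[ K(X_n)\to \KH(X_n)\simeq \KH(X). \]

\begin{prop}\label{prop:shift}
There is an equivalence $F_n(X)\simeq\Sigma^{2n}F_0(X)$, natural in $X$.
\end{prop}

\begin{proof}
If $X=\operatorname{Spec}R$ is smooth, then $A_n(R)$ is regular Noetherian and $F_n(X)=0$. By (a) and (b), $\KH$ is therefore the cdh sheafification of $X\mapsto K(X_n)$.

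Since $\W_n$ is connective, $K^{\mathrm{inv}}(-\otimes\W_n)$ is truncating. By (c), $X\mapsto K^{\mathrm{inv}}(X_n)$ is a cdh sheaf. It follows that
\[ F_n\simeq\fib(H_n\to LH_n),\qquad\text{where } H_n(X)=\HC^-(X_n). \]
By the K\"unneth formula, $\HH(X_n)\simeq\HH(X)\otimes_\Q\HH(A_n(\Q))$ as complexes with circle action. By (d) the second factor is concentrated in degree $2n$, so the circle acts on it trivially. Thus $H_n\simeq\Sigma^{2n}H_0$ as presheaves, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The displayed equivalence is Proposition~\ref{prop:shift} for $X=\operatorname{Spec}R$.

The skeletal filtration of $\KH$ filters the cofiber of $K(R)\to \KH(R)$ by the spectra $\Sigma^pN^pK(R)$ for $p\ge1$. By (e), the homotopy of this cofiber lies in degrees $\ge2-d$. So $\pi_iF_0=0$ for $i\le-d$, and $\pi_iF_n=0$ for $i\le2n-d$. This proves (1).

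If $R$ is regular then $F_0=F_n=0$, so $K(R)\to K(A_n(R))$ is an equivalence. Conversely, if this map is an equivalence then $F_0\simeq F_n\simeq\Sigma^{2n}F_0$. Since $F_0$ is bounded below and $n\geq1$, it vanishes. Then $R$ is regular by (f).
\end{proof}

\section{Applications and Examples}\label{sec:examples}

We give one further application of each half of Theorem~\ref{thm:main}, and then examine the hypotheses.

\subsection{Two invariance theorems}\

\begin{prop}[Criterion for $K$-regularity]
Let $R$ be a discrete ring. Suppose that $1$ is a sum of commutators in the centralizer of each finite subset of $R$. Then $R$ is $K$-regular.
\end{prop}

\begin{proof}
A class in $K_i(R[t_1,\dots,t_p])$ is defined over a finitely generated subring $R_0$. Inductively choose finitely generated subrings $T_m\subset R$ such that $T_m$ commutes with $R_0,T_1,\dots,T_{m-1}$ and $1$ is a sum of commutators in $T_m$. The inclusion of $R_0$ then factors through the ring $R_0\otimes T_\infty$. By Corollary~\ref{cor:infinite} the class comes from $K_i(R_0\otimes T_\infty)$, and hence from $K_i(R)$. So the split injection $K_i(R)\to K_i(R[t_1,\dots,t_p])$ is onto.
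\end{proof}

For a derivation $\delta$ of a discrete ring $R$, let $R[y;\delta]$ be the Ore extension, in which $yr-ry=\delta(r)$. The next statement is an algebraic analogue of Connes' Thom isomorphism \cite{Con}, and its proof imitates Takai duality for crossed products.

\begin{prop}[Thom isomorphism]\label{prop:thom}
If $\delta$ is a locally nilpotent derivation of a discrete $\Q$-algebra $R$, then $\KH(R)\to \KH(R[y;\delta])$ is an equivalence.
\end{prop}

\begin{proof}
Put $R_1=R[y;\delta]$. It carries the locally nilpotent derivation $\delta_1$ which kills $R$ and sends $y$ to $-1$. Put $R_2=R_1[x;\delta_1]$. In $R_2$ the element $x$ commutes with $R$, and $yx-xy=1$.

The ring map $\varphi\colon R\to R_2$ given by $\varphi(r)=\exp(-x\delta)(r)$ has image commuting with both $x$ and $y$. It therefore extends to a map $A_1(R)\to R_2$. This map is an isomorphism: it restricts to an automorphism of $R[x]$, and both sides are free over $R[x]$ on the powers of $y$. By Proposition~\ref{prop:kh}, $\KH(\varphi)$ is an equivalence. The homotopy $\exp(-tx\delta)$ joins $\varphi$ to the inclusion, so the inclusion $R\to R_2$ is a $\KH$-equivalence.

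Applying the same argument to $(R_1,\delta_1)$ gives a ring $R_3\supset R_2$ for which $R_1\to R_3$ is a $\KH$-equivalence. By the two-out-of-six property, so is $R\to R_1$.
\end{proof}

\subsection{The hypotheses cannot be dropped}\

No finite number of variables suffices in Theorem~\ref{thm:rings}.

\begin{exm}
Let $R=\Q[\epsilon]/\epsilon^2$. The map $K(A_n(R))\to \KH(R)\simeq K(\Q)$ is split, so Theorem~\ref{thm:finite} gives
\[ K(A_n(R))\simeq K(\Q)\oplus\Sigma^{2n}K(R,(\epsilon)). \]
The lowest homotopy group of the second summand is a copy of $\Q$ in degree $2n+1$. So the bound in Theorem~\ref{thm:finite}(1) is attained.
\tqed
\end{exm}

In positive characteristic, even a single $K$-group need not reach its limit at a finite stage.

\begin{exm}
For any discrete ring $B$ we have $K_1(B[\epsilon]/\epsilon^2)\cong K_1(B)\oplus B/[B,B]$. For $B=A_1(\F_p)$, commutators with $x$ and $y$ act on the monomials $x^ay^b$ as partial derivatives, up to sign. So $B/[B,B]$ has as a basis the $x^ay^b$ with $a\equiv b\equiv-1 \pmod p$. Taking tensor powers, $K_1(A_n(\F_p[\epsilon]/\epsilon^2))$ is infinite for every finite $n$, while $\KH_1(\F_p[\epsilon]/\epsilon^2)=\F_p^\times$. The transition maps kill the infinite summand, because they multiply it by the class of $1$.
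\tqed
\end{exm}

Theorem~\ref{thm:main} needs $E$ to be finitary.

\begin{exm}
The invariant $\HP(-\otimes\Q)$ is localizing and $\A^1$-invariant, and it is nonzero on $\Ss$. On the other hand, $\HH(A_\infty(\Q))$ is a colimit of the spectra $\Sigma^{2n}\Q$, so it vanishes. Hence $\HP(\W_\infty\otimes\Q)=0$, and Theorem~\ref{thm:main}(2) fails for this invariant at $n=\infty$.
\tqed
\end{exm}

\subsection{General Ore extensions}\

The ring $A_1(R)$ is a filtered deformation of $R[x,y]$. One might therefore expect Proposition~\ref{prop:trivial} to follow from a version of Quillen's theorem on filtered rings, valid for $\KH$ with no regularity hypothesis. The next example shows that no such version exists.

\begin{exm}
Let $R=\F_p[x]/x^p$ and $\delta=d/dx$. Then $R[y;\delta]=A_1(\F_p)/(x^p)$, and its action on $\F_p[y]$ identifies it with the matrix ring $M_p(\F_p[y^p])$. The map $\KH_0(R)\to \KH_0(R[y;\delta])$ is thus multiplication by $p$ on $\Z$, although the associated graded ring of $R[y;\delta]$ is $R[y]$. Since $\delta$ is nilpotent, Proposition~\ref{prop:thom} also fails in positive characteristic.
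\tqed
\end{exm}

We do not know whether Proposition~\ref{prop:thom} holds for all derivations of $\Q$-algebras.

\end{document}
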